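# Gumbel fluctuations for the maximum of the Ising p-spin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ge3$ we prove that the maximum of the Ising pure $p$-spin Hamiltonian has variance of order one and a Gumbel limit law, and that its high peaks converge to a Poisson process. The best previous upper bound on the variance was $o(N)$. We also give a negative answer to a question of Li and Muirhead on stationary sequences with slowly varying covariance.

## 1. Introduction

Li and Muirhead [LM] prove that the maximum of a strongly correlated Gaussian field is asymptotically Gaussian when long-range correlations dominate Chatterjee's variance formula. Their proof does not need to know the mean of the maximum. We address the complementary problem: to prove a *Gumbel* limit for a field that is too strongly correlated to be compared with independent variables, and whose expected maximum is not known to the required accuracy.

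A basic example is the Ising pure $p$-spin model. Let $\Sigma=\{-1,1\}^N$, $\hat\sigma=\sigma/\sqrt N$ and $R(\sigma,\tau)=\hat\sigma\cdot\hat\tau$. For a standard Gaussian tensor $g\in(\mathbb R^N)^{\otimes p}$, put
$$H(\sigma)=\sqrt N\,g\cdot\hat\sigma^{\otimes p},\qquad M=\max_\Sigma H,\qquad m=\mathbb EM .$$
Then $\mathbb EH(\sigma)H(\tau)=N\xi(R(\sigma,\tau))$ with $\xi(r)=r^p$. Let $H'$ be an independent copy, built from a tensor $g'$, and set $H^t=tH+\sqrt{1-t^2}H'$. Let $I$ and $I^t$ be the maximisers of $H$ and $H^t$.

Given $\delta\in(0,1)$, write $\sigma\sim\tau$ if $\xi(R(\sigma,\tau))>\delta^p$. Call $\sigma$ a *peak* if $H(\sigma)\ge H(\tau)$ for all $\tau\sim\sigma$. For even $p$, peaks and maximisers are counted up to sign.

**Theorem 1.** Fix $p\ge3$ and a sufficiently small $\delta>0$. There are $c,C>0$ such that the following hold as $N\to\infty$.

**(a)** $c\le\operatorname{Var}M\le C$, and $\mathbb P(|M-m|>u)\le Ce^{-cu}$ for all $u>0$.

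**(b)** With $y_N=\pi/\sqrt{6\operatorname{Var}M}$ and $\gamma$ Euler's constant,
$$\mathbb P\big(y_N(M-m)+\gamma\le u\big)\to\exp(-e^{-u}).$$

**(c)** The points $y_N(H(\sigma)-m)+\gamma$, where $\sigma$ ranges over the peaks, converge to a Poisson process of intensity $e^{-u}du$.

**(d)** $\mathbb E|R(I,I^s)|^p\le Ce^{-cN(1-s)}+CN^{-5/4}$ for all $s\in[0,1]$.

**(e)** For each fixed $L$, with probability tending to one, $\sim$ is an equivalence relation on $\{H\ge m-L\}$, and inequivalent points of this set have $|R|\le N^{-5/12}$.

The limits in (b) and (c) hold along the full sequence. I do not prove that the bounded sequence $y_N$ itself converges.

Gumbel fluctuations also settle Question 1.5 of [LM], which asks whether slow variation of the covariance suffices for their Gaussian limit.

**Theorem 2.** There is a stationary Gaussian sequence whose covariance $K(n)$ is slowly varying, decreases to $0$ and satisfies $K(n)\log n\to\infty$, and whose maximum has a Gumbel limit along a subsequence. Hence no normalisation gives a standard Gaussian limit.

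### Previous results

The limit of $m/N$ is given by the zero-temperature Parisi formula [AC]. To my knowledge, the best variance bound for $p\ge3$ was $\operatorname{Var}M=o(N)$, due to Chen, Handschy and Lerman [CHL] for even $p$ and to Eldan [Eld] in general. Those papers also prove chaos for fixed $s<1$. No limit law was known for any fixed $p\ge3$.

The upper large deviation rate function was found in [CGKLM] and shown to dominate every quadratic near its minimum. Part (a) shows that it is at least linear. A macroscopic overlap gap was known for even $p\ge4$ [CGPR], and cluster decompositions were known for large $p$ [Tal, Vol. II].

For the *spherical* pure model, Subag and Zeitouni [SZ] proved the Gumbel and Poisson limits. Their proof rests on matching first and second moments of the number of critical points. The Ising model instead has full replica symmetry breaking at low temperature, as predicted by Gardner; see Zhou [Zho].

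The hypothesis $p\ge3$ cannot be removed. For $p=2$, Aronow and Lopatto [AL] show that $cN^{4/15}\le\operatorname{Var}M\le CN^{7/15}$. See also [OAI] for the free energy in that case.

### Method

We first show that two near-maximisers either satisfy $\sigma\sim\tau$ or have covariance $o(1)$ (Sections 3–5). This gives bounded variance. We then show that near-maximisers split into clusters (Section 6), whose maxima are asymptotically Poisson (Section 7). Ehrhard's inequality makes the tail of the limiting intensity log-convex. Prékopa's theorem and symmetry make it log-concave. It is therefore exponential. The internal structure of the clusters and the Parisi formula are never used.

Several ingredients have precedents. Gauge symmetry and log-concavity conditional on a Gibbs sample are used in [AL]. Lemma 3.1(ii) adapts arguments of Latała (see [Tal, Vol. I]) and Chatterjee [Cha]. Deriving Poisson statistics from a small perturbation of the field follows [BL, SZ].

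## 2. Preliminaries

Throughout, $N$ is large and $\lambda=\log N$. An event holds *w.o.p.* (with overwhelming probability) if it has probability $1-O(N^{-k})$ for every $k$, uniformly in the parameters $t,s,q$. Probabilities include any Gibbs samples. All our integrands have polynomially bounded moments, so such exceptional events are negligible in expectations.

We have $cN\le m\le\sqrt{2\log2}\,N<1.18N$. For each of the $N+1$ possible overlaps $q$, put
$$X(\sigma,\tau)=H(\sigma)+H^t(\tau),\qquad M_t(q)=\max_{R(\sigma,\tau)=q}X,\qquad D_t(q)=\frac{2m-\mathbb EM_t(q)}N\ge0 .$$
For $k\in\{1,2\}$ define the *cross terms*
$$P_k(\sigma,\tau)=\sqrt N\,g\cdot(\hat\sigma^{\otimes(p-k)}\otimes\hat\tau^{\otimes k}).$$
Their covariance with $H(\rho)$ is $NR(\rho,\sigma)^{p-k}R(\rho,\tau)^k$.

Let $d(\sigma,\tau)=1-\xi(R(\sigma,\tau))$. The triangle inequality for Hamming distance gives
$$\big||R(\rho,\sigma)|-|R(\rho,\tau)|\big|\le1-|R(\sigma,\tau)|\le1-R(\sigma,\tau)^2\le d(\sigma,\tau),\tag{2.1}$$
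$$|R(\rho,\sigma)-R(\rho,\tau)|\le1-R(\sigma,\tau)\le2d(\sigma,\tau)\qquad(p\text{ odd}).\tag{2.2}$$

Besides Gaussian concentration and Slepian's lemma, we use the following standard facts.

**(F1)** Marginals of log-concave functions are log-concave [Pre]. If a probability measure has a log-concave density with respect to the standard Gaussian, then a linear form of norm $a$ deviates from its mean by more than $u$ with probability at most $2e^{-u^2/2a^2}$. A real log-concave variable $V$ satisfies $\mathbb P(|V-b|>u\,\mathbb E|V-b|)\le Ce^{-cu}$ for every $b$ (Borell's lemma). See [Led].

**(F2)** If $U$ is a maximum of finitely many affine functions of a Gaussian vector, then $u\mapsto\Phi^{-1}(\mathbb P(U\le u))$ is concave [Ehr]. Translating a set by $v$ changes $\Phi^{-1}$ of its standard Gaussian measure by at most $|v|$.

**(F3)** If $f$ is Lipschitz and $\mathbf g^s$ is an $s$-correlated copy of a standard Gaussian vector $\mathbf g$, then [Cha]
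$$\operatorname{Cov}(f(\mathbf g),f(\mathbf g^t))=\int_0^t\mathbb E\,\nabla f(\mathbf g)\cdot\nabla f(\mathbf g^s)\,ds .$$

**(F4)** Let $\langle\cdot\rangle$ average over independent samples $a,a'$ from the Gibbs measure $e^{\beta X}/Z$ of a Gaussian field $X$. If $V$ is centred and jointly Gaussian with $X$, and $\Gamma(a,b)=\operatorname{Cov}(V(a),X(b))$, then
$$\mathbb E\langle V(a)\rangle=\beta\,\mathbb E\langle\Gamma(a,a)-\Gamma(a,a')\rangle.$$
If $X$ has a fixed mean and covariance $\Gamma_t$, then $\partial_t\beta^{-1}\mathbb E\log Z=\frac\beta2\mathbb E\langle\dot\Gamma_t(a,a)-\dot\Gamma_t(a,a')\rangle$. See [Pan, Ch. 1].

**(F5)** W.o.p. the injective norms of $g$ and $g'$ are at most $C\sqrt N$, by a net argument. In that case $|H|,|H'|\le CN$, and flipping $\eta N$ spins changes $H^t$ or $P_k$ by at most $C\sqrt\eta N$.

**Lemma 2.1.**

(i) The laws of $M$ and $M_t(q)$ are log-concave.

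(ii) The density of $M$ is at most $C$ on $[-2N,2N]$. In particular, $\operatorname{Var}M\ge c$.

(iii) Sample $(\sigma,\tau)$ from a Gibbs measure of $X$ on $\Sigma^2$ or on $\{R=q\}$. Given $R(\sigma,\tau)=q$, each of $H(\sigma)$, $H^t(\tau)$, $X(\sigma,\tau)$ and $P_k(\sigma,\tau)$ is log-concave, and deviates from its conditional mean by more than $u$ with probability at most $2e^{-u^2/8N}$.

*Proof.* Signed permutations of coordinates preserve the law of $(g,g')$. They act transitively on $\Sigma$ and on each set $\{R=q\}$.

(i) The event that a given index is a maximiser is a convex cone, on which the maximum is linear. The conditional law of the maximum is therefore log-concave. By symmetry it does not depend on the index.

(ii) This is the argument of [CCK]. The density of $M$ at $u$ is a constant times
$$e^{-u^2/2N}\,\mathbb P\big(H(\tau)-\xi(R(\sigma,\tau))H(\sigma)\le u\,d(\sigma,\tau)\ \text{ for all }\tau\big).$$
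The last factor is nondecreasing in $u$. Integrating over $[u,u+1]$ gives the bound.

(iii) Given the sample, the density of $(g,g')$ with respect to the Gaussian is proportional to $e^{\beta X(\sigma,\tau)}/Z$, which is log-concave. Apply (F1). By symmetry the conditional laws in question depend only on $q$. ∎

Let $h$ be the binary entropy function, and put $s_\beta=h(2/\beta)$ for $\beta\ge4$.

**Lemma 2.2.** If a random probability measure on $\Sigma$ satisfies $\beta\,\mathbb E\langle d(\sigma,\sigma')\rangle\le3$, then its expected entropy is at most $\log2+Ns_\beta$.

*Proof.* Let $\iota\in\{\pm1\}$ be the sign of $R(\sigma,\sigma')$. Given $\sigma'$, the sample $\sigma$ is determined by $\iota$ and the signs $\iota\sigma_i\sigma'_i$. A fraction $(1-|R|)/2\le d/2$ of these signs are negative. Use subadditivity of entropy and concavity of $h$. ∎

For the Gibbs measure of $H$, (F4) gives $\beta N\mathbb E\langle d\rangle=\mathbb E\langle H\rangle\le m$. Since $\log Z$ equals $\beta\langle H\rangle$ plus the entropy,
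$$\mathbb E\log\sum_\sigma e^{\beta H(\sigma)}\le\beta m+\log2+Ns_\beta .\tag{2.3}$$

## 3. Independent copies and cross terms

Define
$$\phi(t,a)=\beta^{-1}\mathbb E\log\sum_{\sigma,\tau}\exp\beta\big(X(\sigma,\tau)+aNR(\sigma,\tau)^2\big),$$
with Gibbs average $\langle\cdot\rangle_{t,a}$. Note that $\phi(t,0)$ does not depend on $t$.

**Lemma 3.1.**

(i) $\phi(0,1/6)\le\phi(0,0)+C$, uniformly in $\beta$. Letting $\beta\to\infty$ gives $D_0(q)\ge q^2/6-C/N$.

(ii) For fixed $\beta\ge1$ and $\eta>0$, $\mathbb E\langle R(\sigma,\tau)^2\rangle_{t,0}\to0$ uniformly over $t\le1-\eta$.

*Proof.* (i) Take $t=0$. Let $\pi_a$ be the expected Gibbs weight of a fixed pair $(\sigma,\tau)$ with overlap $q$. The weight is jointly log-concave in $(g,g',a)$, so $\log\pi_a$ is concave in $a$. Moreover $\pi_0=4^{-N}$ and
$$\partial_a\log\pi_a\big|_{a=0}=\beta N\big(q^2-\mathbb E[R(\sigma',\tau')^2\mid\sigma,\tau]\big),$$
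where $(\sigma',\tau')$ is a second sample.

Given the first sample, the vectors $(\sigma_i\sigma_i')_i$ and $(\tau_i\tau_i')_i$ are independent, exchangeable and identically distributed. Let $\kappa$ be the mean of the product of two distinct coordinates of either vector. The conditional expectation above equals $\kappa^2q^2+(1-\kappa^2)/N$. By (2.1),
$$(1-\kappa)(1-1/N)=\mathbb E\langle1-R(\sigma,\sigma')^2\rangle\le m/(\beta N).$$
So the derivative is at most $2\beta N(1-\kappa)q^2\le2.4Nq^2$. Concavity gives $\pi_a\le4^{-N}e^{0.4Nq^2}$ for $0\le a\le1/6$. By Hoeffding's inequality, $\partial_a\phi=\mathbb E\langle NR^2\rangle_{0,a}\le C$ in this range.

(ii) For $a>0$ we have $\langle R(\sigma,\tau')^2\rangle\le\langle R(\sigma,\tau)^2\rangle$. Indeed, $\beta aN$ times the difference is the symmetrised relative entropy between the Gibbs measure and the product of its marginals. Thus
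$$\partial_t\phi=\beta N\,\mathbb E\langle\xi(R(\sigma,\tau))-\xi(R(\sigma,\tau'))\rangle\le2\beta\,\partial_a\phi .$$
With $t_0=1/(24\beta)$, this gives $\phi(t_0,1/12)\le\phi(0,1/6)\le\phi(t_0,0)+C$.

By convexity in $a$, the function $r(t)=\mathbb E\langle R^2\rangle_{t,0}$ satisfies $r(t_0)\le C/N$. The Hermite expansion shows that $r$ is a power series with nonnegative coefficients and $r(1)\le1$. Hence $r$ is nondecreasing, and Hölder's inequality gives $r(t_0^\vartheta)\le(C/N)^\vartheta$ for $0<\vartheta\le1$. ∎

**Lemma 3.2 (cross terms vanish).** For every $\varepsilon>0$ there is $\eta>0$ with the following property. For each $t\in[0,1]$, w.o.p. every pair with $|R(\sigma,\tau)|\le\eta$ and $H(\sigma),H^t(\tau)\ge m-\eta N$ satisfies $|P_k(\sigma,\tau)|\le\varepsilon N$.

*Proof.* We prove the upper bound on $P_k$; the same argument applies to $-P_k$. Fix $\beta$ with $s_\beta\le\varepsilon^2/1000$, and let $\eta$ be small in terms of $\varepsilon$ and $\beta$. Put $t'=\min(t,1-\eta)$ and use the product Gibbs measure $\langle\cdot\rangle_{t',0}$.

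In the expression (F4) for $\mathbb E\langle P_k\rangle$, every term contains an overlap between samples of the two different systems. So $\mathbb E\langle P_k\rangle=o(N)$ by Lemma 3.1(ii). The same lemma and $\mathbb E\max P_k^2\le CN^2$ give $\mathbb E\langle|P_k|\mathbf 1_{|R|>\eta}\rangle=o(N)$. Hence there is an overlap $q_0\in[-\eta,\eta]$ such that the mean of $P_k$ given $R=q_0$ is at most $\varepsilon N/4$.

By Lemma 2.1(iii) and Markov's inequality, w.o.p. the set
$$\mathcal A=\{R=q_0,\ P_k>\varepsilon N/2\}$$
has Gibbs mass at most $e^{-\varepsilon^2N/200}$.

Suppose a pair as in the statement has $P_k>\varepsilon N$. Flip at most $\eta N$ spins of $\tau$ to make the overlap $q_0$. By (F5), the new pair lies in $\mathcal A$ and satisfies $H(\sigma)+H^{t'}(\tau)\ge2m-C\sqrt\eta N$. By (2.3) and concentration of $\log Z$, w.o.p. every such pair has Gibbs weight at least $\exp(-2s_\beta N-C\beta\sqrt\eta N)$. For small $\eta$ this exceeds the mass of $\mathcal A$, a contradiction. ∎

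## 4. A quantitative overlap gap

Consider the hypothesis
$$\operatorname{Var}M_t(q)\le C\big(\ell^2+ND_t(q)\big)\quad\text{for all }t,q.\tag{V$_\ell$}$$
It holds for $\ell=\sqrt N$ by the Poincaré inequality. By Lemma 2.1(i) and (F1), it implies that w.o.p.
$$M_t(r)\le2m-ND_t(r)+\lambda^2\big(\ell+\sqrt{ND_t(r)}\big)\quad\text{for all overlaps }r.\tag{4.1}$$

**Proposition 4.1.** Let $\delta$ be sufficiently small, depending only on $p$. If (V$_\ell$) holds with $N^{0.1}\le\ell\le\sqrt N$, then for large $N$,
$$D_t(q)\ge\frac{q^2}{24}-\frac{\ell\lambda^8}N\qquad\text{whenever }t\in[0,1]\text{ and }\xi(q)\le\delta^p .$$

*Proof.* Put $\beta=\sqrt{N/\ell}$ and
$$\tilde D_t(q)=\frac1N\Big(2m-\beta^{-1}\mathbb E\log\sum_{R(\sigma,\tau)=q}e^{\beta X(\sigma,\tau)}\Big)\le D_t(q).$$
Let $\theta=C\lambda/\beta^2$ with $C$ large, so that $N\theta=C\ell\lambda$. By (2.3) and Lemma 3.1(i),
$$\tilde D_t(q)\ge-\theta,\qquad\tilde D_0(q)\ge q^2/6-\theta.\tag{4.2}$$

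For two samples from the Gibbs measure on $\{R=q\}$, write
$$x=R(\sigma,\sigma'),\quad x'=R(\tau,\tau'),\quad z=R(\sigma,\tau'),\quad z'=R(\sigma',\tau),$$
and $\bar d=d(\sigma,\sigma')+d(\tau,\tau')$. By (F4), $\tilde D$ is $C^1$ in $t$, and
$$-\partial_t\tilde D_t(q)=\beta\,\mathbb E\langle\xi(q)-\xi(z)\rangle,\qquad\mathbb E\langle X\rangle=\beta N\mathbb E\langle\bar d\rangle-2tN\partial_t\tilde D_t(q).\tag{4.3}$$
Since $\mathbb E\langle X\rangle\le2m$, whenever $\partial_t\tilde D_t(q)\le0$ we have
$$\beta\,\mathbb E\langle\bar d\rangle\le3,\qquad\mathbb E\langle X\rangle\ge2m-N\tilde D_t(q)-N\theta .\tag{4.4}$$
The second bound follows by applying Lemma 2.2 to both marginals.

We compare $\tilde D$ with barriers $B_t(q)$ that are nonincreasing in $t$ and lie strictly below $\tilde D$ at $t=0$, on a given set of overlaps. If the strict inequality ever fails, there is a *first contact* $(t,q)$. There $\tilde D_t\ge B_t$ on the whole set, $\tilde D_t(q)=B_t(q)$, and $\partial_t\tilde D_t(q)\le\partial_tB_t(q)$. In particular, (4.4) holds.

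**Step 1. For odd $p$, $D_t(q)\ge q^2/6-o(1)$ uniformly over $t$ and $q\le0$.**

In this step take $\ell=\sqrt N$, so $\beta=N^{1/4}$. Fix $\varepsilon>0$ and use $B_t(q)=q^2/6-\varepsilon(1+t)$ on $\{q\le0\}$. At a first contact, (4.2) gives $q^2\ge\varepsilon$.

By Lemma 2.1(iii), $H(\sigma)$ and $H^t(\tau')$ are w.o.p. within $\lambda\sqrt N$ of their means, whose sum is $\mathbb E\langle X\rangle$. Also, w.o.p. every $M_t(r)$ is within $\lambda\sqrt N$ of its mean. Since $H(\sigma)+H^t(\tau')\le M_t(z)$, (4.4) gives
$$D_t(z)\le B_t(q)+C\lambda/\sqrt N .$$
For $z<0$ we also have $D_t(z)\ge B_t(z)$. Therefore $z\ge q-C_\varepsilon\lambda/\sqrt N$ w.o.p. As $\xi$ is increasing, (4.3) gives $-\partial_t\tilde D_t(q)\le C_\varepsilon\lambda N^{-1/4}<\varepsilon$. So there is no contact.

**Step 2. The main barrier.**

Return to general $\ell$ and use
$$B_t(q)=(2-t)q^2/24-\lambda^8/\beta^2\qquad\text{on }\{\xi(q)\le\delta^p\}.$$
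At a first contact, (4.2) gives $|q|\ge\lambda^4/\beta$, and (4.4) gives $D_t(q)\le B_t(q)+\theta\le q^2/12$. Hence $|q|\le\delta$, using Step 1 when $p$ is odd. It remains to contradict
$$\beta\,\mathbb E\langle\xi(q)-\xi(z)\rangle\ge q^2/24.\tag{4.5}$$
For even $p$, (2.1) gives $\xi(q)-\xi(z)\le p|q|^{p-1}\bar d\le p\delta q^2\bar d$. With (4.4), this contradicts (4.5) for small $\delta$.

**Step 3. Odd $p$: the overlaps $z,z'$ are not too negative.**

Put $\Delta=(\ell+\sqrt N|q|)\lambda^3$. By (V$_\ell$) and (4.4),
$$\mathbb E\langle|X-\mathbb EM_t(q)|\rangle\le\sqrt{\operatorname{Var}M_t(q)}+N\theta\le C\Delta/\lambda^2 .$$
The energy of a sample is log-concave, so w.o.p. $X(\sigma,\tau)\ge2m-NB_t(q)-C\Delta$. The same holds for $(\sigma',\tau')$. Now
$$M_t(z)+M_t(z')\ge X(\sigma,\tau')+X(\sigma',\tau)=X(\sigma,\tau)+X(\sigma',\tau').$$
With $u=N(D_t(z)+D_t(z'))$, (4.1) yields $u\le2NB_t(q)+C\Delta+2\lambda^2\sqrt u$. This first gives $\sqrt u\le C(\ell+\sqrt N|q|)$, and then $u\le2NB_t(q)+C\Delta$.

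Write $r_-=\min(r,0)$. We have $D_t(r)\ge B_t(r_-)$ for every overlap $r$. Also $\beta\Delta/(N|q|)\le\lambda^{-1}+\lambda^3\ell^{-1/2}\to0$. Therefore w.o.p.
$$z_-^2+(z'_-)^2\le2q^2+o(|q|/\beta),\qquad\text{and in particular}\quad z\ge-2|q|.\tag{4.6}$$
For $p\ge5$, (2.2) now gives $\xi(q)-\xi(z)\le2p(2|q|)^{p-1}\bar d$. This again contradicts (4.5).

**Step 4. The case $p=3$.**

Let $\varepsilon$ be a small absolute constant, and take $\delta$ small in terms of $\varepsilon$. By Step 3 and concentration of the two maxima, a sample has $H(\sigma),H^t(\tau)\ge m-\delta N$ w.o.p. Lemma 3.2 gives $|\mathbb E\langle P_1\rangle|\le2\varepsilon N$. By (F4) and exchangeability of the two samples, this says
$$|\beta\,\mathbb E\langle A\rangle|\le2\varepsilon,\qquad\text{where }A=q-x^2z+t(q^2-x'z^2).\tag{4.7}$$
By (2.1) and (2.2), $|A-(q-z)|\le C(|q|+|z|)\bar d$.

Set $b=3$ if $q>0$ and $b=-5$ if $q<0$. We claim that, for $z\ge-2|q|$,
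$$q^3-z^3\le bq^2(q-z)+4|q_-|(z_-^2-q^2).\tag{4.8}$$
Start from the identity $q^3-z^3=3q^2(q-z)-(z-q)^2(z+2q)$. It gives the claim at once if $q>0$. If $q<0$ and $z\le0$, use $-(z+2q)\le4|q|$ and $(z-q)^2=z^2-q^2+2q(q-z)$. If $q<0<z$, the left side of (4.8) is negative and the right side is positive.

It follows that, for $z\ge-2|q|$,
$$q^3-z^3\le bq^2A+4|q_-|(z_-^2-q^2)+C\varepsilon q^2\bar d .$$
For $z\le\varepsilon$ this is (4.8) combined with the bound on $A-(q-z)$. For $z>\varepsilon$, the left side is at most $\delta^3-\varepsilon^3$ and the right side is at least $-C\delta^2$.

Average this inequality, using (4.4), (4.6), (4.7) and the fact that $z$ and $z'$ have the same law. We obtain
$$\beta\,\mathbb E\langle q^3-z^3\rangle\le(C\varepsilon+o(1))q^2$$
with $C$ absolute. This contradicts (4.5). ∎

Fix $\delta$ from now on. Proposition 4.1 and (4.1) show that, under (V$_\ell$), for each $t$, w.o.p.
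$$H(\sigma)+H^t(\tau)\le2m-NR(\sigma,\tau)^2/48+\ell\lambda^8\qquad\text{for all }\sigma\not\sim\tau.\tag{4.9}$$

## 5. Chaos and bounded variance

Put $c_1=\delta^4/200$ and $\mathbf g=(g,g')$.

**Lemma 5.1.** Let $J=J(\mathbf g)\in\Sigma$ be measurable. Suppose that, for some $t$, $H^t(J)\ge m-c_1N$ with probability at least $1-Ce^{-cN}$. Let $J^s=J(\mathbf g^s)$. Then
$$\psi(s):=\mathbb P(J\sim J^s)\le Ce^{-cN(1-s)} .$$

*Proof.* Put $\kappa=\delta^4/2$. Proposition 4.1 with $\ell=\sqrt N$ gives $D_s(q)\ge4c_1$ if $\xi(q)\le\delta^p$ and $q^2\ge\kappa$. Since $|D_s-D_0|\le Cs$, Lemma 3.1(i) gives the same bound for $|q|\ge\delta$ and $s\le s_0$, where $s_0>0$ is a constant.

The fields $H^t$ built from $\mathbf g$ and $\mathbf g^s$ have the joint law of $(H,H^s)$. By Gaussian concentration there is therefore $\omega\le e^{-cN}$ such that
$$\mathbb P(J\not\sim J^s,\ R(J,J^s)^2>\kappa)\le\omega\ \text{ for all }s,\qquad\psi(s)\le\omega\ \text{ for }s\le s_0 .$$

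Let $J_1,J_2$ be conditionally independent copies of $J^s$ given $\mathbf g$. Then $(J_1,J_2)$ has the law of $(J,J^{s^2})$. Put $\mathcal A=\{J_1\sim J,\ J_2\sim J\}$, so $\mathbb P(\mathcal A)\ge\psi(s)^2$. Testing against the unit tensor $\hat J^{\otimes2}$ gives
$$\mathbb E[R(J_1,J_2)^2\mathbf 1_{\mathcal A}\mid\mathbf g]=\big|\mathbb E[\hat J_1^{\otimes2}\mathbf 1_{J_1\sim J}\mid\mathbf g]\big|^2\ge\delta^4\,\mathbb P(\mathcal A\mid\mathbf g).$$
The mean of the left side is at most $\psi(s^2)+\kappa\mathbb P(\mathcal A)+\omega$. Hence
$$\kappa\psi(s)^2\le\psi(s^2)+\omega .$$
By induction on $k$, $\psi(s)\le(2/\kappa)\,\omega^{2^{-k}}$ whenever $s^{2^k}\le s_0$. The least such $k$ satisfies $2^k\le C/(1-s)$. ∎

**Proof of Theorem 1(a) and (d).** We first improve (V$_{\sqrt N}$). If $D_t(q)\ge c_1/2$, then $\operatorname{Var}M_t(q)\le4N\le CND_t(q)$.

Otherwise, let $(J_1,J_2)$ attain $M_t(q)$. Since $H(J_1)\ge M_t(q)-\max H^t$, concentration shows that $J_1$ satisfies the hypothesis of Lemma 5.1, and that $H(J_1)\ge m-ND_t(q)-\lambda\sqrt N$ w.o.p. The same holds for $J_2$ with $H^t$. By (4.9) with $\ell=\sqrt N$, w.o.p. either $J_i\sim J_i^s$ or
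$$R(J_i,J_i^s)^2\le C\big(D_t(q)+\lambda^8N^{-1/2}\big).$$

The gradient of $M_t(q)$ is a sum of two terms, one for each $J_i$. The quadratic form $V\mapsto\mathbb E\,V(\mathbf g)\cdot V(\mathbf g^s)$ is positive semidefinite. So (F3) and Lemma 5.1 give
$$\operatorname{Var}M_t(q)\le2N\sum_{i=1}^2\int_0^1\mathbb E|R(J_i,J_i^s)|^p\,ds\le C+CN\big(D_t(q)+\lambda^8N^{-1/2}\big)^{3/2}.$$
Thus (V$_\ell$) holds with $\ell=N^{0.13}$.

Since $M_1(1)=2M$ and $D_1(1)=0$, log-concavity now gives $M\ge m-N^{0.14}$ w.o.p. Applying (4.9) with the new $\ell$, we find that for each $t$, w.o.p.
$$\sigma\not\sim\tau,\quad H(\sigma),H^t(\tau)\ge m-N^{0.14}\quad\Longrightarrow\quad|R(\sigma,\tau)|\le\varepsilon_N:=N^{-5/12}.\tag{5.1}$$
Together with Lemma 5.1 for $J=I$, this proves (d). By (F3),
$$\operatorname{Var}M\le N\int_0^1\mathbb E|R(I,I^s)|^p\,ds\le C .$$
Lemma 2.1 and (F1) give the rest of (a). ∎

## 6. Clusters

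Let $S(L)=\{H\ge m-L\}$ and $S=S(\lambda^3)$. The next proposition and (5.1) prove Theorem 1(e).

**Proposition 6.1.** For each fixed $L$, with probability tending to one, $\sim$ is an equivalence relation on $S(L)$. The number of classes is tight.

Let $Y(\rho)=\tilde g\cdot\hat\rho^{\otimes p}$ be an independent copy of $H/\sqrt N$. Since $H+aY$ has the law of $\sqrt{1+a^2/N}\,H$, part (a) shows that $\max(H+aY)-m$ has uniformly exponential tails for fixed $a$. In this section $\beta=N^2$, and $G_Y$ is the Gibbs measure of $H+Y$. Its samples lie in $S$ w.o.p., because $H=2(H+Y)-(H+2Y)$.

For $\sigma\not\sim\tau$ in $S$, put
$$w_{\sigma,\tau}(\rho)=R(\rho,\sigma)^{p-2}R(\rho,\tau)^2 .$$
This function detects common neighbours. It is at least $\delta^p$ if $\rho\sim\sigma$ and $\rho\sim\tau$. On the event (5.1) with $t=1$, its absolute value is at most $\varepsilon_N$ at every other $\rho\in S$.

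*Proof.* **Step 1.** Let $\tilde Y$ be another independent copy of $Y$. Sample $\sigma,\sigma'$ from $G_Y$ and $\tau,\tau'$ from $G_{\tilde Y}$. We claim that
$$\beta\,\mathbb P(\sigma\not\sim\tau,\ \sigma'\sim\sigma,\ \sigma'\sim\tau)\to0.\tag{6.1}$$
Write $w=w_{\sigma,\tau}$. By Lemma 3.2 and (F4),
$$o(1)=\frac1N\mathbb E\langle P_2\mathbf 1_{\sigma\not\sim\tau}\rangle=\beta\,\mathbb E\big\langle\mathbf 1_{\sigma\not\sim\tau}\,[w(\sigma)-w(\sigma')+w(\tau)-w(\tau')]\big\rangle.\tag{6.2}$$
Also $\beta\mathbb E\langle d(\sigma,\sigma')\rangle\le C$, and likewise for $\tau,\tau'$.

Consider the term $w(\sigma)-w(\sigma')$. On $\{\sigma\not\sim\tau,\ \sigma'\not\sim\tau\}$, exchanging $\sigma$ and $\sigma'$ lets us replace it by
$$R(\sigma,\tau)^2\big(1-R(\sigma,\sigma')^{p-2}\big)\le2\varepsilon_Nd(\sigma,\sigma').$$
On $\{\sigma\not\sim\tau,\ \sigma'\sim\tau\}$, (2.1) gives $d(\sigma,\sigma')\ge\delta/2$, so
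$$w(\sigma)-w(\sigma')\le(4\varepsilon_N/\delta)\,d(\sigma,\sigma')-\delta^p\mathbf 1_{\sigma'\sim\sigma}.$$

Treat $w(\tau)-w(\tau')$ in the same way. When $\tau'\not\sim\sigma$, exchanging $\tau$ and $\tau'$ replaces it by $R(\sigma,\tau)^{p-2}(1-R(\tau,\tau')^2)\le\varepsilon_Nd(\tau,\tau')$. When $\tau'\sim\sigma$, it is at most $(4\varepsilon_N/\delta)d(\tau,\tau')$. Inserting these bounds in (6.2) proves (6.1).

**Step 2.** We show that a failure of transitivity makes a contribution of order one to (6.1).

Let $\Omega_L$ be the event, depending only on $H$, that (5.1) holds with $t=1$, that $M\le m+L$, and that
$$\mathbb P(\max(H+2Y)\le m+L\mid H)\ge0.9 .$$
Then $\liminf_N\mathbb P(\Omega_L)\ge1-Ce^{-cL}$. Fix $H\in\Omega_L$. For $\sigma_0\in S(L)$, let
$$\mathcal B(\sigma_0)=\{\sigma\in S:d(\sigma,\sigma_0)\le\delta/4\}.$$
By (2.1) and (5.1), every point of $\mathcal B(\sigma_0)$ has the same neighbours in $S$ as $\sigma_0$.

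Suppose that $\sigma_0\not\sim\tau_0$ in $S(L)$ have a common neighbour $\rho_0\in S(L)$. Let $W$ be the set of their common neighbours in $S$. Write $\mathcal B=\mathcal B(\sigma_0)$ and $w=w_{\sigma_0,\tau_0}$. The sets $\mathcal B$ and $W$ are disjoint.

Put $a=4(2L+5)/\delta$ and $s_1=(2a+2L+5)/\delta^p$. For $0\le s\le s_1$, translate $\tilde g$ by
$$v_s=a\,\hat\sigma_0^{\otimes p}+s\,\hat\sigma_0^{\otimes(p-2)}\otimes\hat\tau_0^{\otimes2}.$$
This replaces $Y$ by $Y_s=Y+a\xi(R(\cdot,\sigma_0))+sw$. Write $G_s=G_{Y_s}$.

Let $\mathcal E$ be the event that $\max(H+2Y)\le m+L$ and that the three standard Gaussians $Y(\sigma_0)$, $Y(\rho_0)$ and $\tilde g\cdot(\hat\sigma_0^{\otimes(p-2)}\otimes\hat\tau_0^{\otimes2})$ lie in $[-3,3]$. It has probability at least $0.8$. On $\mathcal E$ we have $H+Y\le(H+m+L)/2$. Consequently $H+Y_s-m$ satisfies the following bounds.

- It tends to $-\infty$ uniformly off $S$.
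- It is at least $a-L-3$ at $\sigma_0$.
- It is at most $a-L-5+o(1)$ on $S\setminus(\mathcal B\cup W)$, and on all of $S\setminus\mathcal B$ when $s=0$.
- It is at most $a+L+o(1)$ on $S\setminus W$.
- It is at least $a+L+2$ at $\rho_0$ when $s=s_1$.

So, up to errors $2^Ne^{-\beta}$, we have $G_0(\mathcal B)=1$, $G_{s_1}(W)=1$ and $G_s(\mathcal B\cup W)=1$ for all $s$. Since $|w|\le1$, we also have $\partial_sG_s(W)\le2\beta G_s(W)(1-G_s(W))$. Therefore
$$\int_0^{s_1}\beta\,G_s(\mathcal B)G_s(W)\,ds\ge1/3\quad\text{on }\mathcal E .$$

On $\mathcal E$, the Cameron–Martin density $\exp(-\tilde g\cdot v_s-|v_s|^2/2)$ is bounded below by a positive constant depending on $L$. Undoing the translation gives
$$\beta\,\mathbb E[G_Y(\mathcal B)G_Y(W)\mid H]\ge c_L .\tag{6.3}$$
The case $s=0$ of this argument involves only $\sigma_0$, and shows that
$$\mathbb E[G_Y(\mathcal B(\sigma))\mid H]\ge c_L\quad\text{for every }\sigma\in S(L).\tag{6.4}$$

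If $\sigma\in\mathcal B$, $\sigma'\in W$ and $\tau\in\mathcal B(\tau_0)$, then the event in (6.1) occurs. By (6.3) and (6.4), the left side of (6.1) is thus at least
$$c_L^2\,\mathbb P(\Omega_L\text{ holds and }\sim\text{ is not transitive on }S(L)).$$
So this probability tends to zero. Inequivalent points have disjoint sets $\mathcal B(\cdot)$, so by (6.4) there are at most $1/c_L$ classes on $\Omega_L$. Both conclusions pass to smaller $L$, so letting $L\to\infty$ completes the proof. ∎

## 7. The Poisson and Gumbel limits

By part (a), every subsequence has a further subsequence along which $M-m$ converges in law. Let $F$ be the limiting distribution function. It is continuous by Lemma 2.1(ii). Put $\Lambda=-\log F$ on the interval $(u_0,\infty)=\{F>0\}$. It suffices to prove (b) and (c) along this subsequence.

**Step 1. Resampling.** Let $T=T_N\to\infty$ so slowly that $T\le\log\log N$ and, with probability tending to one, $\sim$ splits $S(6T)$ into at most $\log\log N$ classes $\mathcal C_j$. This is possible by Proposition 6.1. We work with such $H$, satisfying also (5.1) with $t=1$. Put
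$$\alpha=(1+T/N)^{-1/2},\qquad H_*=\alpha(H+\sqrt T\,Y),\qquad U_j=\max_{\mathcal C_j}H_*-m .$$
The field $H_*$ has the law of $H$.

By (a), $\max(H+2\sqrt TY)\le m+4T$ with probability tending to one. Since $H=2(H+\sqrt TY)-(H+2\sqrt TY)$, we then have
$$\{H_*\ge m-T\}\subset S(6T).\tag{7.1}$$
On this event, the peaks of $H_*$ above $m-T$ are exactly the maximisers of the classes with $U_j>-T$.

Let $f_j(u)=\mathbb P(U_j>u\mid H)$ and $\psi_j=\Phi^{-1}(1-f_j)$. For any $\sigma\in\mathcal C_j$ and $a>0$, translating $\tilde g$ by $a\hat\sigma^{\otimes p}$ raises $H_*$ on all of $\mathcal C_j$ by at least $a\alpha\sqrt T\delta^p$. By (F2),
$$\psi_j\text{ is concave and }(C/\sqrt T)\text{-Lipschitz}.\tag{7.2}$$

**Step 2. Conditional independence.** Given $H$, covariances of $H_*$ between different classes are at most $\zeta=TN^{-5/4}$ in absolute value. Compare $H_*$ with the field that has the same conditional law on each class but is independent between classes.

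Add a common $N(0,\zeta)$ variable to one of these fields, and independent $N(0,\zeta)$ variables, one per class, to the other. This orders the covariances, and it can be done either way round. The added variables are w.o.p. at most $N^{-1/2}$ in absolute value. By Slepian's lemma and (7.2), the conditional joint distribution function of the $U_j$ is uniformly within $O(N^{-1/2}\log\log N)$ of the product of its marginals.

Consider any event determined by the positions of the $U_j$ relative to finitely many fixed levels. Its probability is a signed sum of at most $C^{\log\log N}$ values of this distribution function. For such events we may therefore treat the $U_j$ as conditionally independent, with error $o(1)$.

**Step 3. Poisson convergence.** Two conditionally independent copies of $H_*$ have correlation $\alpha^2$, and $N(1-\alpha^2)=\alpha^2T$. For a 1-Lipschitz function $f$, (F3) and (d) give
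$$\operatorname{Var}\mathbb E[f(\max H_*-m)\mid H]\le N\int_0^{\alpha^2}\mathbb E|R(I,I^s)|^p\,ds\le Ce^{-cT}+CN^{-1/4}\to0 .$$
With (7.1), Step 2 and the continuity of $F$, this yields
$$\prod_j(1-f_j(u))\to F(u)\quad\text{in probability}.\tag{7.3}$$

Fix $u>u_0$. Let $a_j$ be the conditional probability that $U_j$ is the only class maximum above $u$. Then $a_j\ge f_j(u)\prod_i(1-f_i(u))-o(1)$. By (7.1) and Lemma 5.1,
$$\mathbb E\sum_ja_j^2\le\mathbb P(I\sim I^{\alpha^2})+o(1)\to0 .$$
Together with (7.3), this shows that
$$\max_jf_j(u)\to0,\qquad\sum_jf_j(u)\to\Lambda(u)\qquad\text{in probability}.\tag{7.4}$$
By the Poisson limit theorem, the centred peak heights converge on $(u_0,\infty)$ to a Poisson process whose mean number of points above $u$ is $\Lambda(u)$.

**Step 4. $\Lambda$ is log-convex.** Write $\bar\Phi=1-\Phi$. The function $\log\bar\Phi(a)+a^2/2$ is convex, so
$$\bar\Phi\big(\tfrac{a+b}2\big)^2\le e^{(a-b)^2/4}\,\bar\Phi(a)\bar\Phi(b).$$
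Since $f_j=\bar\Phi\circ\psi_j$, (7.2) gives
$$f_j\big(\tfrac{u+v}2\big)\le e^{C(u-v)^2/T}\sqrt{f_j(u)f_j(v)} .$$
Sum over $j$, and use Cauchy–Schwarz and (7.4). We obtain $\Lambda(\frac{u+v}2)^2\le\Lambda(u)\Lambda(v)$ for $u,v>u_0$.

**Step 5. $\Lambda$ is log-concave.** Fix $v>u_0$, and for $u\ge v$ put
$$Q_N(u)=\mathbb P\big(M>m+u,\ \ H(\tau)\le m+v\text{ for all }\tau\not\sim I\big).$$
By symmetry, for a fixed $\sigma$, this is a constant multiple of
$$\mathbb P\big(H(\sigma)>m+u,\ \ H\le H(\sigma)\text{ on }\Sigma,\ \ H(\tau)\le m+v\text{ for all }\tau\not\sim\sigma\big).$$
These constraints define a convex set of pairs $(g,u)$. So $Q_N$ is log-concave by Prékopa's theorem.

Apply the definition of $Q_N$ to $H_*$. On (7.1), the event says that one $U_j$ exceeds $u$ and all the others are at most $v$. By Step 3, $Q_N(u)\to\Lambda(u)e^{-\Lambda(v)}$. Hence $\Lambda$ is log-concave on $(u_0,\infty)$.

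**Step 6. Conclusion.** Steps 4 and 5 give $\Lambda(\frac{u+v}2)^2=\Lambda(u)\Lambda(v)$. The function $\Lambda$ is continuous, tends to $\infty$ as $u\downarrow u_0$, and tends to $0$ at $+\infty$. It has no zero, since the identity rules out a least zero. So $\log\Lambda$ is affine, which forces $u_0=-\infty$ and $\Lambda(u)=Ae^{-yu}$ with $A,y>0$.

By the tail bound in (a), all moments of $M-m$ converge. The limit has mean zero, so $A=e^{-\gamma}$. Its variance is $\pi^2/(6y^2)$, so $y_N\to y$ along the subsequence. This proves (b) and (c), and completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Let $f_j$, $j\ge1$, be independent smooth stationary Gaussian processes on $\mathbb R$ with covariances $(1+t^2)^{-1/j}$. By the classical Gumbel theorem for smooth processes [LLR, Ch. 8], we can choose $L_j\ge3$ and constants $\mu_j$ such that, with $b_j=\sqrt{2\log L_j}$,
$$b_j\Big(\max_{[0,L_j]}f_j-\mu_j\Big)$$
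converges to the Gumbel law as $j\to\infty$. Put $a_1=1$, $a_{j+1}=2^{-j}a_j/b_j$, and
$$X_n=\sum_ja_jf_j(n/r_j).$$

We choose the scales $r_j$ recursively. The partial sum $X^{<j}$ over indices below $j$ has polynomially decaying covariance. Let $v_j^2$ be its variance. By Berman's theorem [LLR, Ch. 4], for fixed $\varepsilon>0$ its maximum over a block of length $\varepsilon r$ is $v_j\sqrt{2\log r}+o_{\mathbb P}(1)$ as $r\to\infty$. Since $f_j$ is uniformly continuous on $[0,L_j]$, we can take $r_j$ so large that
$$\Big|\max_{0\le n\le r_jL_j}X_n^{<j+1}-v_j\sqrt{2\log r_j}-a_j\max_{[0,L_j]}f_j\Big|\le\frac{a_j}{jb_j}$$
with probability at least $1-1/j$. We also require $r_j\ge r_{j-1}L_{j-1}$ for $j\ge2$, and $\log r_j\ge j/a_{j+1}^2$.

Since $\mathbb E\max_{[0,1]}|f_i|\le C$, the terms $i>j$ change the maximum over $0\le n\le r_jL_j$ by $O_{\mathbb P}(a_{j+1})=o_{\mathbb P}(a_j/b_j)$. So the maximum of $X$ has a Gumbel limit along the lengths $r_jL_j$.

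The covariance $K(n)=\sum_ja_j^2(1+n^2/r_j^2)^{-1/j}$ decreases to zero. For $r_j\le n\le r_{j+1}$ we have $K(n)\ge a_{j+1}^2/2$, so $K(n)\log n\ge j/2$.

For fixed $J$, the first $J$ terms of $K$ decay polynomially and are therefore $o(K(n))$. When $n$ is replaced by $un$ with $u\ge1$, each remaining term changes by a factor in $[u^{-2/J},1]$. Hence $K$ is slowly varying. Normalising the variance to one and applying convergence of types completes the proof. ∎
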